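# REFLECTION, COLLECTIONWISE HAUSDORFF SPACES AND SATURATED IDEALS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show in ZFC, with no assumption on the continuum, that if every first countable $<\kappa$-collectionwise Hausdorff space is collectionwise Hausdorff, then every $\kappa$-complete ideal extends to an $\omega_1$-saturated $\sigma$-ideal. Reflection of metrizability has the same consequence. The resulting lower bound on $\kappa$ is optimal. For spaces of character $<\kappa$ we obtain a necessary and sufficient condition for reflection. In the last section we assume GCH and determine, for every $\theta$ below the first measurable cardinal, whether the square of the $\theta$-fan has a $\theta$-good subset.

## §1 Introduction

Topological reflection theorems are usually proved from large cardinals, and one would like to know how much of the large cardinal can be recovered from the topology. This paper recovers saturated ideals from the reflection of collectionwise Hausdorffness.

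A subset of a space is *separated* if its points have pairwise disjoint neighborhoods. The space is *$<\kappa$-cwH* if its closed discrete sets of size $<\kappa$ are separated, and *cwH* if all its closed discrete sets are. For uncountable $\kappa$, let $\mathrm{Refl}(\kappa)$ say that every first countable $<\kappa$-cwH space is cwH. We consider the general forms of problems of Fleissner and Hamburger.

**Question 1.** For which $\kappa$ does $\mathrm{Refl}(\kappa)$ hold?

**Question 2.** For which $\kappa$ is a first countable space metrizable whenever all its subspaces of size $<\kappa$ are?

Fleissner [F1] built counterexamples from non-reflecting stationary sets, and Todorcevic from square sequences (see [LL], [EGKTT]). Shelah [S2] obtained them from several other hypotheses, including MA $+\ \neg$CH. After the Levy collapse of a supercompact cardinal, the failure of cwH reflects below $\aleph_2$ in first countable spaces that are locally of size $\le\aleph_1$ [S1]. LaBerge and Landver [LL] removed the local assumption at the price of separating only a subset of full size. We know of no published ZFC counterexample, even for $\kappa=\aleph_2$; see [Fu] for a survey.

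Full reflection is known above an $\omega_1$-strongly compact cardinal [BM]. It also holds at $\kappa=\mathfrak c$ after adding supercompact many random or Cohen reals, by Nyikos's measure argument [N] and by the endowments of Dow, Tall and Weiss [DTW]. In all these situations, $\kappa$-complete ideals extend to $\sigma$-ideals with ccc quotients.

Our main result, Theorem 2, is that **reflection always implies this extension property**. Hence $\kappa$ is at least the first cardinal carrying a nontrivial $\omega_1$-saturated $\sigma$-ideal, and this bound can be attained. In particular, reflection at $\aleph_2$ fails in ZFC. Theorem 3 shows that for spaces of character $<\kappa$, reflection is equivalent to the existence of $\kappa$-complete ccc extensions with a weak form of endowment.

## §2 Majorities and First Countable Collectionwise Hausdorff Spaces

We first reduce both questions to one combinatorial statement.

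A *coloring* of $X$ is a map $c:[X]^2\to\omega$. It is *bounded on* $Y\subseteq X$ if some $f:Y\to\omega$ satisfies $c(x,y)\le\max(f(x),f(y))$ for all distinct $x,y\in Y$. It is *bounded* if it is bounded on $X$.

Let $\mathcal A$ be a $\sigma$-field of subsets of $I$. All ideals of $\mathcal A$ will be proper and closed under countable unions. An ideal *on* $I$ is an ideal of $\mathcal P(I)$. The members of a given ideal $\mathcal N$ are called *null*. We say that $\mathcal N$ is

- *$\kappa$-proper* if $I$ is not the union of fewer than $\kappa$ null sets;
- *saturated* if $\mathcal A$ contains no uncountable disjoint family of non-null sets.

Every $\kappa$-complete ideal is $\kappa$-proper. So is the *fine ideal* on $[X]^{<\kappa}$, which consists of the sets disjoint from $\{Y:C\subseteq Y\}$ for some countable $C\subseteq X$. A function on $I$ is *measurable* if its fibers are in $\mathcal A$. We write $[x\le n]$ for $\{\gamma\in I:x(\gamma)\le n\}$, and similarly for other conditions.

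Let $\delta$ be regular and uncountable. A family $L\subseteq\mathcal A$ is

- *monotone* if $a\in L$, $b\in\mathcal A$ and $a\setminus b\in\mathcal N$ imply $b\in L$;
- *$\delta$-absorbing* if every cover of $I$ by fewer than $\delta$ members of $\mathcal A$ has a finite subfamily whose union is in $L$;
- a *$\delta$-majority for $\mathcal N$* if it is monotone and $\delta$-absorbing, and $a\cap b\notin\mathcal N$ for all $a,b\in L$.

A *majority* is an $\omega_1$-majority. For example, the sets of measure $>1/2$ form a majority for the null ideal of a probability measure. The notion is a weak version of the endowments of [DTW].

A sequence of sets is *point-finite* if each point belongs to only finitely many of its terms. We will use the following observation.

$(*)$ *No infinite sequence of members of a majority is point-finite.*

Indeed, if $\langle a_k:k<\omega\rangle$ were such a sequence, the sets $I\setminus\bigcup_{k\ge j}a_k$ would form an increasing cover. One of them would belong to the majority and miss $a_j$.

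**Lemma 1.** *If a $\kappa$-proper ideal $\mathcal N$ of a $\sigma$-field $\mathcal A$ has no majority, then some set of size $\le|\mathcal A|^{\aleph_0}$ has an unbounded coloring that is bounded on every subset of size $<\kappa$.*

*Proof.* Let $X$ be the set of measurable maps $I\to\omega$. Let $c(x,y)$ be the least $n$ such that $[x\le n]\cap[y\le n]$ is not null.

Given $Y\in[X]^{<\kappa}$, choose $\gamma$ outside all the null sets of the form $[x\le n]\cap[y\le n]$ with $x,y\in Y$. Then $f(x)=x(\gamma)$ bounds $c$ on $Y$.

Suppose that $f$ bounds $c$ on $X$. Increasing $f$, we may assume that $[x\le f(x)]$ is never null. Put
$$L_n=\{a\in\mathcal A:\ [x\le n]\setminus a\in\mathcal N\text{ for some $x$ with }f(x)\le n\}.$$
Each $L_n$ is monotone, and any two of its members have non-null intersection. The same is true of the family $L$ of sets that belong to $L_n$ for all large $n$.

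Let $a_0\subseteq a_1\subseteq\cdots$ cover $I$, and suppose that no $a_j$ is in $L$. Choose $n_0<n_1<\cdots$ with $a_j\notin L_{n_j}$. Let $x(\gamma)=n_j$, where $j$ is least with $\gamma\in a_j$. Then $[x\le n_j]=a_j$, so $a_j\in L_{n_j}$ as soon as $n_j\ge f(x)$. This is a contradiction. So $L$ is a majority, contrary to the hypothesis. ∎

**Theorem 1.** *Let $\kappa$ be an uncountable cardinal. TFAE*

1. $\mathrm{Refl}(\kappa)$.
2. *Every first countable space whose subspaces of size $<\kappa$ are metrizable is metrizable.*
3. *Every coloring that is bounded on all sets of size $<\kappa$ is bounded.*
4. *Every $\kappa$-proper ideal on a set has a majority.*

*Proof.* $(1)\Rightarrow(3)$ and $(2)\Rightarrow(3)$: Let $c$ be a coloring of $X$ that is bounded on all sets of size $<\kappa$. We adapt the Gruenhage–Tamano space of [LL, §2]. Form $S$ by adding to $X$ an isolated point $(\{x,y\},k)$ for each pair and each $k<c(x,y)$. The basic neighborhoods of $x\in X$ are
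$$U_n(x)=\{x\}\cup\{(\{x,y\},k):y\ne x,\ n\le k<c(x,y)\}.$$
Then $S$ is a zero-dimensional Moore space in which $X$ is closed and discrete. For $x\neq y$, the sets $U_n(x)$ and $U_m(y)$ are disjoint exactly when $c(x,y)\le\max(n,m)$. So a subset of $X$ is separated exactly when $c$ is bounded on it. The other points are isolated, so $S$ is $<\kappa$-cwH.

Each $U_n(x)$ is metrizable: give $x$ weight $0$ and $(\{x,y\},k)$ weight $2^{-k}$, and let the distance between distinct points be the larger weight. A subspace of $S$ of size $<\kappa$ is a topological sum of singletons and subspaces of such sets, so it is metrizable. Thus either (1) or (2) implies that $X$ is separated, and so $c$ is bounded.

$(3)\Rightarrow(4)$: This is Lemma 1.

For the remaining implications, let $X$ be first countable, with decreasing open bases $\langle U_n(p):n<\omega\rangle$. Let $L$ be a majority for the fine ideal on $[X]^{<\kappa}$. Any two members of $L$ share an element $Y$ that contains any prescribed finite subset of $X$.

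$(4)\Rightarrow(1)$: Let $X$ be $<\kappa$-cwH and let $D$ be closed and discrete. For each $Y\in[X]^{<\kappa}$, fix a separation $\{U_{f_Y(p)}(p):p\in D\cap Y\}$. For $p\in D$, choose $n_p$ with
$$\{Y:p\in Y,\ f_Y(p)\le n_p\}\in L.$$
Any two of these sets meet, so the $U_{n_p}(p)$ separate $D$.

$(4)\Rightarrow(2)$: Fix a compatible metric $d_Y$ on each $Y\in[X]^{<\kappa}$. For $q\in X$ and $n<\omega$, choose a basic neighborhood $G_n(q)$ so small that
$$a_{q,n}=\{Y:q\in Y,\ \operatorname{diam}_{d_Y}(G_n(q)\cap Y)\le2^{-n}\}\in L.$$
Let $U$ be a neighborhood of $p$. The sets
$$b_n=\{Y:p\in Y,\text{ and }d_Y(y,z)>2^{-n}\text{ for all }y\in U_n(p)\cap Y,\ z\in Y\setminus U\}$$
increase to $\{Y:p\in Y\}$, so some $b_n$ is in $L$.

No $G_n(q)$ contains both a point $y\in U_n(p)$ and a point $z\notin U$, since some $Y\in a_{q,n}\cap b_n$ would contain $y$ and $z$. So the star of $U_n(p)$ in the cover $\{G_n(q):q\in X\}$ lies in $U$. These covers therefore form a strong development of the $T_1$ space $X$. By Moore's metrization theorem [E, 5.4.2], $X$ is metrizable. ∎

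## §3 Saturated Ideals

In this section we extract a saturated ideal from a majority, and then draw the topological conclusions.

There is a precedent in the theory of sequential cardinals. A sequentially continuous but discontinuous real function on a Cantor cube yields a Maharam submeasure, and hence a saturated ideal (see [BGJ], which builds on work of Plebanek). A majority gives sequential continuity only at $\emptyset$ and $I$, so we need a different argument. It uses Ulam's matrix on $\omega_1$.

**Main Lemma.** *Let $\delta$ be regular and uncountable. Let $\mathcal A$ be a field of subsets of $I$ that is closed under unions of size $\aleph_1$ and unions of size $<\delta$. If a $\delta$-complete ideal $\mathcal N$ of $\mathcal A$ has a $\delta$-majority, then $\mathcal N$ extends to a $\delta$-complete saturated ideal of $\mathcal A$.*

*Proof.* Let $L$ be a $\delta$-majority and assume that there is no such extension. We will contradict $(*)$.

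A *gauge* is a measurable map $u:I\to\omega_1$. Call $\mathcal K\subseteq\mathcal A$ *closed* if, for every $a\in\mathcal A$ and every gauge $u$,
$$\big(a\cup[u\ge\alpha]\in\mathcal K\text{ for all }\alpha<\omega_1\big)\ \Longrightarrow\ a\in\mathcal K.$$

**Claim 1.** *Every monotone, $\delta$-absorbing, closed family $\mathcal K$ contains $\emptyset$.*

*Proof.* Suppose $\emptyset\notin\mathcal K$. Enumerate the gauges as $\langle u_\nu:\nu<\lambda\rangle$. We will choose sets $N_\nu=[u_\nu\ge\alpha_\nu]$ by recursion. For finite $p\subseteq\lambda$ and $v\in[\lambda]^{<\delta}$, write
$$N_p^v=\bigcup_{\nu\in p}\Big(N_\nu\setminus\bigcup_{\mu\in v\cap\nu}N_\mu\Big).$$
This set shrinks as $v$ grows. Call $p$ *heavy* if $N_p^v\in\mathcal K$ for every $v$. The empty set is not heavy, and whether a nonempty $p$ is heavy depends only on the choices made up to $\max p$. We arrange that no $p$ is heavy.

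Suppose that no finite subset of $\nu$ is heavy, but every choice of $\alpha_\nu$ creates a heavy set. Then for each $\alpha<\omega_1$ there is a finite $p_\alpha\subseteq\nu$ such that
$$N^v_{p_\alpha}\cup[u_\nu\ge\alpha]\in\mathcal K\quad\text{for every }v.$$
Take an uncountable $Z\subseteq\omega_1$ on which the $p_\alpha$ form a $\Delta$-system with root $p$, and put $q_\alpha=p_\alpha\setminus p$. Fix $v$. For $\alpha\in Z$, let
$$v_\alpha=v\cup\bigcup_{\beta\in Z\cap\alpha}q_\beta,\qquad b_\alpha=N^{v_\alpha}_{q_\alpha}.$$

The sequence of the $b_\alpha$ is point-finite. For suppose that $\gamma\in b_{\beta_j}$, where $\beta_0<\beta_1<\cdots$, and let $\mu_j\in q_{\beta_j}$ witness this. The $\mu_j$ are distinct, $\gamma\in N_{\mu_j}$, and $\mu_j\in v_{\beta_{j+1}}$. Hence $\mu_{j+1}<\mu_j$ for every $j$, which is impossible.

So we can define a gauge by
$$u(\gamma)=\max\big(\{u_\nu(\gamma)\}\cup\{\alpha\in Z:\gamma\in b_\alpha\}\big).$$
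For $\beta<\omega_1$ and $\alpha\in Z\setminus\beta$,
$$N^v_p\cup[u\ge\beta]\ \supseteq\ N^{v_\alpha}_{p_\alpha}\cup[u_\nu\ge\alpha]\in\mathcal K.$$
Since $\mathcal K$ is closed, $N^v_p\in\mathcal K$. As $v$ was arbitrary, $p$ is heavy, a contradiction. This completes the recursion.

Let $\mathcal J$ consist of the members of $\mathcal A$ that are covered by a null set together with fewer than $\delta$ of the $N_\nu$. It is closed under unions of size $<\delta$.

Suppose that $I\in\mathcal J$, as witnessed by a null set $a$ and the $N_\nu$ with $\nu\in v_0$. For each finite $p$, fix $v(p)$ with $N_p^{v(p)}\notin\mathcal K$. By the regularity of $\delta$, there is $v\supseteq v_0$ of size $<\delta$ that includes $v(p)$ for each finite $p\subseteq v$. The sets $a$ and $N^v_{\{\nu\}}$, for $\nu\in v$, cover $I$. So $N^v_p\in\mathcal K$ for some finite $p\subseteq v$. This is impossible, because $N_p^v\subseteq N_p^{v(p)}$. Thus $\mathcal J$ is proper.

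Finally, given disjoint sets $a_\alpha\in\mathcal A$ for $\alpha<\omega_1$, some $u_\nu$ has value $\alpha$ on each $a_\alpha$. Then $a_\alpha\subseteq N_\nu$ for all large $\alpha$. So $\mathcal J$ is saturated, contrary to our assumption. ∎

For each $\eta<\omega_1$, fix an injection $e_\eta:\eta\to\omega$. For a gauge $u$, $\xi<\omega_1$ and $n<\omega$, put
$$P(u,\xi,n)=\{\gamma:u(\gamma)>\xi\text{ and }e_{u(\gamma)}(\xi)\le n\}.$$
As $n$ grows, these sets increase to $[u>\xi]$. For fixed $u$ and $n$, each point lies in $P(u,\xi,n)$ for at most $n+1$ values of $\xi$.

A *list* is a sequence $w=\langle w_i:i<\omega_1\rangle$ of gauges. Given $w$, a sequence $s$ of countable ordinals of length $\le\omega_1$, and a finite $p\subseteq\operatorname{dom}s$, put
$$R(s)=\bigcap_{i\in\operatorname{dom}s}[w_i\le s(i)],\qquad E(s,p,n)=\bigcup_{i\in p}\big(R(s{\restriction}i)\cap P(w_i,s(i),n)\big),$$
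where $R(\emptyset)=I$.

For $m,n,r<\omega$ we define a game $G(w,m,n,r)$ between players One and Two. It starts from a pair $(s_0,a)$, where $s_0$ is a countable sequence of countable ordinals and $a\in\mathcal A$. The *current sequence* is initially $s_0$. Each round produces a set, called its *piece*.

- In each of the first $m$ rounds, One plays a countable sequence $s$ extending the current sequence, possibly equal to it. Let $i$ be its length. Two plays a countable ordinal, and One answers with a larger countable ordinal $\xi$. The piece is $R(s)\cap P(w_i,\xi,n)$, and the current sequence becomes $s^\frown\xi$.
- One then extends the current sequence to a function $t:\omega_1\to\omega_1$.
- In each of the last $r$ rounds, One plays a gauge $u$ and Two plays $\alpha<\omega_1$. The piece is $R(t{\restriction}\alpha)\cap[u\ge\alpha]$.

One wins if the union of $a$ and the $m+r$ pieces belongs to $L$.

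**Claim 2.** *For every list $w$ and every $t:\omega_1\to\omega_1$, there are $p,n,r$ such that One has a winning strategy in $G(w,0,n,r)$ from $(\emptyset,E(t,p,n))$ that begins by playing $t$.*

*Proof.* Let $L_0=L$. Let $a\in L_{r+1}$ if there is a gauge $u$ such that
$$a\cup(R(t{\restriction}\alpha)\cap[u\ge\alpha])\in L_r\quad\text{for all }\alpha<\omega_1.$$
Let $L_\omega=\bigcup_rL_r$. All these families are monotone, and we must show that some $E(t,p,n)$ is in $L_\omega$.

The displayed sets decrease with $\alpha$. If they all belong to $L_\omega$, then a single $L_r$ contains them for unboundedly many $\alpha$, and hence for all $\alpha$. So:

(i) If $a\cup(R(t{\restriction}\alpha)\cap[u\ge\alpha])\in L_\omega$ for all $\alpha$, then $a\in L_\omega$.

Write $R=R(t)$ and consider the monotone family
$$\mathcal K=\{a\in\mathcal A:E(t,p,n)\cup(a\cap R)\in L_\omega\text{ for some }p,n\}.$$
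By Claim 1, it suffices to prove that $\mathcal K$ is closed and $\delta$-absorbing.

For a gauge $u$, put
$$Q_\alpha(u)=(R(t{\restriction}\alpha)\setminus R)\cup(R\cap[u\ge\alpha]).$$
Let $u'$ be the gauge that agrees with $u$ on $R$ and sends $\gamma\notin R$ to the least $i$ with $w_i(\gamma)>t(i)$. Then $Q_\alpha(u)=R(t{\restriction}\alpha)\cap[u'\ge\alpha]$. We show:

(ii) If for uncountably many $\alpha$ there are $p_\alpha,n_\alpha$ with $E(t,p_\alpha,n_\alpha)\cup(a\cap R)\cup Q_\alpha(u)\in L_\omega$, then $a\in\mathcal K$.

We may assume that $n_\alpha=n$ is constant and that the $p_\alpha$ form a $\Delta$-system with root $p$. Given $\beta<\omega_1$, take one of these $\alpha$ with $\alpha\ge\beta$ and $(p_\alpha\setminus p)\cap\beta=\emptyset$. Both $E(t,p_\alpha\setminus p,n)$ and $Q_\alpha(u)$ lie in $Q_\beta(u)$. Hence
$$E(t,p,n)\cup(a\cap R)\cup Q_\beta(u)\in L_\omega$$
for every $\beta$. Applying (i) with $u'$ proves (ii).

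It follows at once from (ii) that $\mathcal K$ is closed. Now let $\mathcal U\subseteq\mathcal A$ be a cover of $I$ of size $<\delta$.

If $\delta>\omega_1$, then the sets $E(t,\{i\},n)$ for $i<\omega_1$ and $n<\omega$, together with the sets $a\cap R$ for $a\in\mathcal U$, form a cover of size $<\delta$. Some finite union of them is in $L$. So some finite union from $\mathcal U$ is in $\mathcal K$.

If $\delta=\omega_1$, fix $\alpha<\omega_1$. Use the countable cover consisting of the $E(t,\{i\},n)$ for $i<\alpha$, the $a\cap R$ for $a\in\mathcal U$, and $R(t{\restriction}\alpha)\setminus R$. We obtain $p_\alpha$, $n_\alpha$ and a finite union $a_\alpha$ from $\mathcal U$ such that
$$E(t,p_\alpha,n_\alpha)\cup(a_\alpha\cap R)\cup Q_\alpha(0)\in L,$$
where $0$ is the zero gauge. Uncountably many of the $a_\alpha$ coincide, and (ii) puts their common value in $\mathcal K$. ∎

**Claim 3.** *For every list $w$ there are $m,n,r$ such that One has a winning strategy in $G(w,m,n,r)$ from $(\emptyset,\emptyset)$.*

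*Proof.* Call a countable sequence $s$ *favorable* if, for some finite $p\subseteq\operatorname{dom}s$ and some $m,n,r$, One has a winning strategy in $G(w,m,n,r)$ from $(s,E(s,p,n))$. We must show that $\emptyset$ is favorable.

If $s$ is favorable and has limit length, then a proper initial segment of $s$ is favorable. Any initial segment whose domain includes $p$ will do, because One's first move extends the sequence.

Next suppose that $s$ has length $i$ and that every $s^\frown\xi$ is favorable. There are only countably many possible witnesses $(p,m,n,r)$, so one of them works for uncountably many $\xi$. We have
$$E(s^\frown\xi,p,n)\subseteq E(s,p\cap i,n)\cup\big(R(s)\cap P(w_i,\xi,n)\big).$$
So One wins $G(w,m+1,n,r)$ from $(s,E(s,p\cap i,n))$ by playing $s$, answering Two with one of these $\xi$, and then following the strategy for $s^\frown\xi$. Thus $s$ is favorable.

If $\emptyset$ were not favorable, these two observations would let us build $t:\omega_1\to\omega_1$ with no favorable initial segment. But for the $p$ given by Claim 2, $t{\restriction}i$ is favorable whenever $p\subseteq i$. ∎

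We now finish the proof of the Main Lemma. Partition $\omega_1$ into uncountable sets $C_k$, for $k<\omega_1$. By recursion on $k$ we define a list $w^k$, a strategy $\sigma_k$, and gauges $g_i$ for $i\in C_k$.

Let $w^k_i=g_i$ if $i\in\bigcup_{j<k}C_j$, and let $w^k_i=0$ otherwise. Let $\sigma_k$ be a winning strategy in some $G(w^k,m_k,n_k,r_k)$ from $(\emptyset,\emptyset)$. A play according to $\sigma_k$ is determined by finitely many countable ordinals, so $\sigma_k$ uses at most $\aleph_1$ gauges. Choose $\langle g_i:i\in C_k\rangle$ to include all of them.

Take $K\subseteq\omega_1$ of order type $\omega$ on which $(m_k,n_k,r_k)$ has a constant value $(m,n,r)$. We play as Two against all the $\sigma_k$, $k\in K$, simultaneously, so that the pieces of each round form a point-finite sequence. Write $R^k$ for $R$ computed from $w^k$.

*The first $m$ rounds.* Suppose that $\sigma_k$ has played $s_k$, of length $i_k$. Choose $\beta<\omega_1$ above all values of all the $s_k$. Moving in the games one after another, we force the answers $\xi_k$ to be distinct and greater than $\beta$. The pieces are
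$$R^k(s_k)\cap P(w^k_{i_k},\xi_k,n).$$

Suppose that $\gamma$ lies in the pieces indexed by an infinite $K'\subseteq K$. For $j\in K'$ the gauge $w^j_{i_j}$ is not zero, so $w^k_{i_j}=g_{i_j}$ for all $k\ge j$. If $j<k$ are in $K'$ and $i_j<i_k$, then
$$g_{i_j}(\gamma)\le s_k(i_j)<\beta<\xi_j<g_{i_j}(\gamma),$$
which is absurd. So $i_k$ is non-increasing along $K'$, and is eventually equal to some $i$. But then $\gamma\in P(g_i,\xi_k,n)$ for infinitely many distinct $\xi_k$, which is also impossible.

*The last $r$ rounds.* Let $t_k$ be the function played by $\sigma_k$. In a given round, $\sigma_k$ plays $g_{\pi(k)}$ for some $\pi(k)\in C_k$. In all the games, play the same $\alpha$, chosen above $\pi(j)$ and $t_k(\pi(j))$ for all $j,k\in K$.

Let $j<k$ be in $K$. On the $j$th piece, $g_{\pi(j)}\ge\alpha$. Since $w^k_{\pi(j)}=g_{\pi(j)}$, on the $k$th piece we have $g_{\pi(j)}\le t_k(\pi(j))<\alpha$. So the pieces of this round are pairwise disjoint.

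Let $a_k$ be the union of the pieces in the $k$th game. Each $a_k$ is in $L$. There are only $m+r$ rounds, so $\langle a_k:k\in K\rangle$ is point-finite. This contradicts $(*)$. ∎

Theorem 1 and the Main Lemma, with $\delta=\omega_1$, now give our main result.

**Theorem 2.** *Suppose that $\mathrm{Refl}(\kappa)$ holds or, equivalently, that metrizability of first countable spaces reflects below $\kappa$. Then every $\kappa$-proper ideal on a set, and in particular every $\kappa$-complete one, extends to a saturated ideal.* ∎

Let $\mu_0$ be the least cardinal carrying a saturated ideal that contains all singletons, and put $\mu_0=\infty$ if there is none. We recall three facts due to Ulam, Tarski and Solovay (see [J, Chapters 10 and 22] and [Ka, §16]).

- Every saturated ideal on a set is $\mu_0$-complete.
- Every $\mathfrak c^+$-complete saturated ideal on a set has an *atom*, that is, a non-null set that cannot be split into two non-null sets. Hence $\mu_0$, if it exists, is either $\le\mathfrak c$ or the first measurable cardinal.
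- If $\mu_0$ exists, it is weakly Mahlo and a limit of weakly Mahlo cardinals.

The sets containing a given atom modulo the ideal form an ultrafilter, which is at least as complete as the ideal. Recall also that $\kappa$ is *$\omega_1$-strongly compact* if, for every $X$, some countably complete ultrafilter on $[X]^{<\kappa}$ is disjoint from the fine ideal [BM].

**Corollary.** *$\mathrm{Refl}(\kappa)$ implies $\kappa\ge\mu_0$. If $\mu_0>\mathfrak c$, then $\mathrm{Refl}(\kappa)$ holds if and only if $\kappa$ is $\omega_1$-strongly compact.*

*Proof.* If $\kappa<\mu_0$, then $\kappa^+<\mu_0$. So the ideal of bounded subsets of $\kappa^+$ has no saturated extension, and Theorem 2 applies.

If $\mu_0>\mathfrak c$, any saturated extension of a fine ideal has an atom, which gives the required ultrafilter. Conversely, such an ultrafilter is a majority for the fine ideal. This is all that was used in $(4)\Rightarrow(1)$ of Theorem 1. ∎

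For spaces of character $<\kappa$ we get an exact condition.

**Theorem 3.** *Let $\kappa$ be regular and uncountable. TFAE*

1. *Every $<\kappa$-cwH space in which each point has character $<\kappa$ is cwH.*
2. *Every $\kappa$-complete ideal on a set extends to a $\kappa$-complete saturated ideal that has a majority.*

*If $\kappa>\mathfrak c$, these hold if and only if $\kappa$ is strongly compact. If $\kappa=\mu_0$, they hold if and only if $\mathrm{Refl}(\kappa)$ does.*

*Proof.* $(1)\Rightarrow(2)$: We show that every $\kappa$-complete ideal $\mathcal N$ on a set $I$ has a $\kappa$-majority. The Main Lemma then gives a $\kappa$-complete saturated extension, and the same assertion applied to that extension gives (2).

Let $D$ be the set of covers of $I$ that have size $<\kappa$, consist of non-null sets, and are closed under finite unions. Add to $D$ an isolated point $\{(\mathcal U,a),(\mathcal V,b)\}$ whenever $\mathcal U\ne\mathcal V$, $a\in\mathcal U$, $b\in\mathcal V$ and $a\cap b$ is null. For $a\in\mathcal U$, the basic neighborhood $W(\mathcal U,a)$ consists of $\mathcal U$ and the isolated points containing some $(\mathcal U,a')$ with $a'\supseteq a$.

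For $\mathcal U\neq\mathcal V$, the sets $W(\mathcal U,a)$ and $W(\mathcal V,b)$ meet exactly when $a\cap b$ is null. By $\kappa$-completeness, each non-null set has non-null intersection with some member of each $\mathcal V\in D$. It follows that the space is $T_1$ and the basic neighborhoods are clopen. Each point has character $<\kappa$, and $D$ is closed and discrete.

Given fewer than $\kappa$ members of $D$, choose $\gamma$ outside all the null sets $a\cap b$ that arise from them. Picking a set containing $\gamma$ from each cover gives a separation. So the space is $<\kappa$-cwH, and by (1) there is a separation $\{W(\mathcal U,a_{\mathcal U}):\mathcal U\in D\}$.

The non-null finite unions from any cover of size $<\kappa$ form a member of $D$. Hence the sets containing some $a_{\mathcal U}$ modulo $\mathcal N$ form a $\kappa$-majority.

$(2)\Rightarrow(1)$: Let $D$ be closed and discrete in a space as in (1). For $Y\in[D]^{<\kappa}$, fix a separation $\{U_Y(p):p\in Y\}$. The sets $\{Y:p\notin Y\}$ generate a $\kappa$-complete ideal on $[D]^{<\kappa}$. Extend it as in (2), and let $L$ be a majority for the extension.

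Fix $p\in D$, and let $U$ range over a local base at $p$ of size $<\kappa$. The sets
$$a(p,U)=\{Y:p\in Y,\ U\subseteq U_Y(p)\}$$
form a directed family whose union has null complement. By saturation and $\kappa$-completeness, the same is true of the union of a countable subfamily. So some $a(p,U_p)$ is in $L$. Any two members of $L$ meet, so the $U_p$ separate $D$.

If $\kappa>\mathfrak c$, the extension in (2) has an atom. So every $\kappa$-complete filter extends to a $\kappa$-complete ultrafilter, and $\kappa$ is strongly compact. Conversely, such an ultrafilter is a majority for its dual ideal, which is saturated.

Finally, (1) implies $\mathrm{Refl}(\kappa)$. If $\kappa=\mu_0$ and $\mathrm{Refl}(\kappa)$ holds, then the extensions given by Theorem 2 are $\kappa$-complete. They have majorities by Theorem 1, so (2) holds. ∎

**Remark.** The bound $\mu_0$ can be attained both above and at the continuum. Magidor [M] showed that the first strongly compact cardinal $\kappa$ can be the first measurable. Forcing CH by a small partial order preserves this, and then $\kappa=\mu_0$ and $\mathrm{Refl}(\kappa)$ holds.

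Now add $\kappa$ random reals. By a theorem of Kunen (see [F2]), every $\kappa$-complete filter extends to a $\kappa$-additive probability measure on the whole power set. So $\mathrm{Refl}(\mathfrak c)$ holds by Theorem 3, and $\mu_0\le\mathfrak c=\kappa$. A ccc forcing cannot lower $\mu_0$, because the ground model sets forced into a saturated ideal by a given condition form a saturated ideal. Hence $\mathfrak c=\mu_0$.

## §4 Squares of Fans and Integer-Valued Functions

The Main Lemma also applies to small fields, and this lets us control the size of the examples.

The fan $F_{\theta,\omega}$ consists of $\theta$ convergent sequences with their limits identified to a point $*$. A subset of $F_{\theta,\omega}^2$ is *$\theta$-good* if $(*,*)$ is in its closure but not in the closure of any of its subsets of size $<\theta$. By the Gruenhage–Tamano theorem, as presented in [LL, Theorem 1], the existence of a $\theta$-good set is equivalent to each of the following.

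- Some first countable $<\theta$-cwH space has a closed discrete set of size $\theta$ that is not separated.
- There are finite downward closed sets $H_{\alpha\beta}\subseteq\omega\times\omega$, for $\alpha<\beta<\theta$, such that the conditions $(f(\alpha),f(\beta))\notin H_{\alpha\beta}$ have a solution $f$ on each subset of $\theta$ of size $<\theta$, but not on $\theta$.

Call a coloring of $\theta$ *critical* if it is unbounded but is bounded on each subset of size $<\theta$. A critical coloring gives a $\theta$-good set: take $H_{\alpha\beta}=\{(n,m):n,m<c(\alpha,\beta)\}$.

For regular $\theta$, it also gives a non-extendible initially weakly bounded $\theta$-family in the sense of [LL, §4]. Put $h_\beta(\alpha)=c(\alpha,\beta)$ for $\alpha<\beta$. If $f$ bounds $c$ on an initial segment, then $h_\beta<f+f(\beta)+1$ for every $\beta$ in that segment. If some $g$ satisfied $h_\beta<g+n_\beta$ for all $\beta<\theta$, then $\beta\mapsto2\max(g(\beta),n_\beta)$ would bound $c$.

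**Lemma 2.** *Let $\theta$ be infinite with $\theta^{\aleph_1}=\theta$. There are a field $\mathcal A$ of size $\theta$, closed under unions of size $\aleph_1$, and a $\theta$-proper ideal $\mathcal N$ of $\mathcal A$ with the following property. If $\mathcal N$ has a saturated extension, then there is a weakly inaccessible $\mu\le\theta$ with the tree property such that either $2^\mu>\theta$ or $\mu\ge\mu_0$.*

*Proof.* For large $\chi$, take $M\prec H(\chi)$ of size $\theta$, closed under $\omega_1$-sequences, with $\theta+1\subseteq M$. Let $I=[\theta]^{<\theta}$ and $\mathcal A=M\cap\mathcal P(I)$. Let $\mathcal N$ be the restriction of the fine ideal to $\mathcal A$, and suppose that $\mathcal J$ is a saturated extension.

Let $\mu$ be the least length of a sequence $\langle a_\alpha:\alpha<\mu\rangle\in M$ of members of $\mathcal J$ whose union is not in $\mathcal J$. The sets $\{Y:\alpha\notin Y\}$ show that $\mu\le\theta$. By minimality, $\mu$ is regular and uncountable.

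On $\bigcup_\alpha a_\alpha$, let $g(\gamma)$ be the least $\alpha$ with $\gamma\in a_\alpha$. Call $B\in M\cap\mathcal P(\mu)$ *small* if $g^{-1}[B]\in\mathcal J$. Bounded sets in $M$ are small, and $\mu$ is not. The union of a sequence in $M$ of fewer than $\mu$ small sets is small. Every disjoint family of non-small sets is countable.

Suppose that $\mu=\nu^+$. Following Ulam, take in $M$ a sequence of injections $d_\eta:\eta\to\nu$, for $\eta<\mu$. For each $\xi<\mu$ there is $\zeta<\nu$ such that $\{\eta>\xi:d_\eta(\xi)=\zeta\}$ is not small. One $\zeta$ works for uncountably many $\xi$, and the corresponding sets are disjoint. This contradiction shows that $\mu$ is weakly inaccessible.

If there is a $\mu$-Aronszajn tree, there is one in $M$ with underlying set $\mu$. The nodes whose cones are not small form a subtree of height $\mu$ with countable levels. Since $\mu>\omega_1$ is regular, Kurepa's theorem (see [Ka, §7]) gives this subtree a cofinal branch. So $\mu$ has the tree property.

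Finally, if $2^\mu\le\theta$, then $\mathcal P(\mu)\subseteq M$, and the small sets witness $\mu\ge\mu_0$. ∎

**Theorem 4.** *Let $\theta$ be infinite with $\theta^{\aleph_1}=\theta$. If no weakly inaccessible cardinal $\le\theta$ has the tree property, then $\theta$ has a critical coloring.*

*Proof.* The ideal of Lemma 2 has no saturated extension. By the Main Lemma it has no majority, and Lemma 1 gives the coloring. ∎

In particular, $2^{\aleph_1}=\aleph_2$ gives a non-extendible initially weakly bounded $\omega_2$-family, and a first countable $<\aleph_2$-cwH space of size $\aleph_2$ that is not cwH. This applies to the Levy collapse models of [LL].

Consistent examples at singular cardinals appear in [FS], [Ko] and [BL]. Under GCH we can decide every case below the first measurable cardinal.

**Theorem 5.** *Assume GCH. Let $\theta$ be an uncountable cardinal with no measurable cardinal below it. TFAE*

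1. *$F_{\theta,\omega}^2$ has a $\theta$-good subset.*
2. *$\theta$ has a critical coloring.*
3. *$\operatorname{cf}\theta>\omega$ and $\theta$ is not weakly compact.*

*Proof.* We have seen that $(2)\Rightarrow(1)$.

$(1)\Rightarrow(3)$: Take sets $H_{\alpha\beta}$ as above. If $\theta$ is weakly compact, the tree of solutions on proper initial segments has a cofinal branch. This gives a solution on $\theta$, a contradiction.

Suppose that $\theta=\sup_n\theta_n$, where the $\theta_n<\theta$ increase. For each $n$, there are fewer than $\theta$ patterns $\langle H_{\alpha\beta}:\alpha<\theta_n\rangle$ with $\beta\ge\theta_n$. Take a solution on $\theta_n$ together with one representative of each pattern, and give every other $\beta$ the value of its representative. The resulting $f_n:\theta\to\omega$ satisfies all the conditions with $\alpha<\theta_n$. Let $n(\beta)$ be least with $\beta<\theta_{n(\beta)}$. Then $f(\beta)=\max_{n\le n(\beta)}f_n(\beta)$ is a solution on $\theta$, again a contradiction.

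$(3)\Rightarrow(2)$: Under GCH, $\mu_0$ is the first measurable cardinal, so $\theta\le\mu_0$.

*Case 1: $\theta=\omega_1$.* Let $c(\xi,\eta)=e_\eta(\xi)$ for $\xi<\eta$. Every coloring of a countable set is bounded. A bound for $c$ would be constant on an uncountable set, contradicting the injectivity of some $e_\eta$.

*Case 2: $\operatorname{cf}\theta>\omega_1$.* Then $\theta^{\aleph_1}=\theta$. Suppose that $\mu$ is as in Lemma 2. If $\mu<\theta$, then $2^\mu\le\theta$, so $\mu_0\le\mu<\theta$. If $\mu=\theta$, then $\theta$ is inaccessible and has the tree property, so it is weakly compact. Both are excluded. So the ideal of Lemma 2 has no saturated extension, and we conclude as in Theorem 4.

*Case 3: $\operatorname{cf}\theta=\omega_1<\theta$.* Take an increasing cofinal sequence of successor cardinals $\theta_i\ge\aleph_2$, for $i<\omega_1$. Let $\mathcal A_i$ and $\mathcal N_i$ be given by Lemma 2 for $\theta_i$, on disjoint sets $I_i$. By Case 2, no $\mathcal N_i$ has a saturated extension.

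Let $I=\bigcup_iI_i$, and let $z$ have value $i$ on $I_i$. Let $\mathcal A^*$ consist of the sets whose trace on each $I_i$ is in $\mathcal A_i$, and define $\mathcal N^*$ from the $\mathcal N_i$ in the same way. A saturated extension of $\mathcal N^*$ would have to contain every $I_i$, which is impossible by Ulam's argument on $\omega_1$. By the Main Lemma, $\mathcal N^*$ has no majority.

Let $\mathcal A$ consist of those $a\in\mathcal A^*$ that contain or miss $I_i$ for each sufficiently large $i$. This is a $\sigma$-field of size $\theta=\theta^{\aleph_0}$, and $\mathcal N=\mathcal N^*\cap\mathcal A$ is $\theta$-proper. By Lemma 1, it remains to show that $\mathcal N$ has no majority.

Suppose that $L$ is one. Let $L_n$ be the set of $a\in\mathcal A^*$ such that
$$(a\cap[z\le\xi])\cup P(z,\xi,n)\in L$$
for uncountably many $\xi$. The $L_n$ are monotone and increase with $n$. No $L_n$ contains an infinite point-finite sequence, since choosing distinct $\xi$'s for its terms would contradict $(*)$.

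If $a_0\subseteq a_1\subseteq\cdots$ are in $\mathcal A^*$ and cover $I$, then for each $\xi$ the displayed condition holds for some $a_j$ and some $n$. One pair $(j,n)$ works for uncountably many $\xi$, so $a_j\in L_n$. The complements of the $a_{j'}$ form a point-finite sequence, so $I\setminus a_{j'}\notin L_n$ for some $j'\ge j$. Therefore the monotone family
$$L^*=\{a\in\mathcal A^*:\text{for some }n,\ a\in L_n\text{ and }I\setminus a\notin L_n\}$$
is $\omega_1$-absorbing.

Let $a,b\in L^*$ have witnesses $n\le m$. If $a\cap b$ were null, then $I\setminus b\in L_n\subseteq L_m$, contrary to the choice of $m$. So $L^*$ is a majority for $\mathcal N^*$, a contradiction. ∎

When $\mu_0\le\mathfrak c$ and $\kappa>\mu_0$, we have not shown that the extensions in Theorem 2 can be chosen to carry majorities. Our results on the exact size of the examples also depend on cardinal arithmetic. This leaves two questions.

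**Question 3.** Does $\mathrm{Refl}(\kappa)$ imply that every $\kappa$-proper ideal on a set extends to a saturated ideal that has a majority?

**Question 4.** Does ZFC give a critical coloring of every regular uncountable cardinal below the first weakly inaccessible?
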